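\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\0}{\mathbf{0}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Sing}{Sing}
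\DeclareMathOperator{\Spec}{Spec}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{pro}{Proposition}
\theoremstyle{definition}
\newtheorem*{notat}{Notation}

\begin{document}

\title{Least zero of a cubic form in ten variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every cubic form $C\in\Z[X_1,\ldots,X_n]$ with $n\ge 10$ is shown to have
a non-trivial integer zero whose size is polynomial in the coefficients.
The range of $n$ is best possible.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F\in\Z[X_1,\ldots,X_n]$ be a non-zero form, and let $\|F\|$ be the
largest modulus of its coefficients. We write $\Lambda_n(F)$ for the least
value of $\max_i|x_i|$ over the non-trivial integer zeros $\x$ of $F$, with
$\Lambda_n(F)=\infty$ if there are none. For isotropic quadratic forms,
Cassels \cite{cassels} proved that $\Lambda_n(F)\ll_n\|F\|^{(n-1)/2}$. Our
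concern is with the number of variables needed for a polynomial bound to
hold for every cubic form $F=C$.

When $n$ is very large such bounds are due to Pitman \cite{pitman} and
Schmidt \cite{schmidt}. Browning, Dietmann and Elliott \cite{BDE}, improving
on the theses of Elliott and Lloyd, showed that
$$
\Lambda_n(C)\ll\|C\|^{360000}\qquad(n\ge 17).
$$
The method of Heath-Brown \cite{HB14} was subsequently made uniform in $C$
by Bernert \cite{bernert} and by Xiao and Li \cite{XL}, who thereby reached
$n\ge14$. The exponents in \cite{XL} run from $138500$ for $n=14$ down to
$70932$ for $n\ge18$. Bernert also raised the problem of extracting a bound
from Heath-Brown's work \cite{HB10} on non-singular forms in ten variables.

Very recently Bonolis, Browning, Glas and Wang \cite{BBGW} have settled the
Artin--Davenport conjecture, which asserts that $\Lambda_n(C)<\infty$ for
$n\ge10$. They work with a fixed form, assumed to have no rational zero, and
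their implied constants depend on it. We know of no polynomial bound for
general cubic forms with $10\le n\le 13$. The following result covers the
whole range.

\begin{thm}\label{main}
There is an absolute constant $E>0$ such that
$$
\Lambda_n(C)\le(2\|C\|)^{E}
$$
for every non-zero cubic form $C\in\Z[X_1,\ldots,X_n]$ with $n\ge10$.
\end{thm}

No hypothesis is made about the singular locus. The condition $n\ge10$ cannot
be relaxed. Indeed, if $N$ is the norm form of a cubic field in which $p$ is
inert, then the nonary form $G=N(\x)+pN(\y)+p^2N(\z)$ has no non-trivial
zero. Moreover, a power of $\|C\|$ is needed. For an integer $B\ge 2$ the
form
$$
C=G(X_2-BX_1,\ldots,X_{10}-BX_9)
$$
has $\|C\|\ll B^3$ and $\Lambda_{10}(C)=B^9$, so that $E\ge3$. Our proof
uses a compactness argument and does not supply a numerical value for $E$.
In particular we do not improve the explicit exponents known for $n\ge14$,
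and the best exponent remains to be found.

The plan of the proof is that of \cite{BBGW}. One applies the Kloosterman
form of the circle method and stratifies the dual variable $\vv$ according
to the size of the complete exponential sums. From \cite{BBGW} we also take
the use of Kempf's theorem, the dimension bounds in Lemma~\ref{l:dim}(i) and
(ii), the use of Gysin maps following Raskin and Smith \cite{RS}, and the
stratified sieve behind Lemma~\ref{l:sieve}. As we need all of these
uniformly in $C$, we give proofs. No result of \cite{BBGW} is assumed.

Two further ingredients make a uniform treatment short. The first concerns
the stratum $Z_j$ on which the sums modulo $p$ may exceed their expected
size by a factor $p^{j/2}$. The duality argument in \cite{BBGW} confines the
rational points of the $j$th stratum to codimension $j+1$, and is supplemented
by results on dimension growth. By applying Kempf's theorem on conormal
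spaces we obtain codimension $\frac32(j+1)$, and need no such supplement.
The second is Lemma~\ref{l:poisson}, which develops a Poisson summation
argument from \cite{HB10} so as to treat the cube-full moduli and the
oscillatory integral together, in residue classes. It applies to high powers
of bad primes as well as good ones, and takes the place of the cube-root
Hensel lifting analysis in \cite{BBGW}.

\begin{notat}
We put $M=\|C\|$ and $|\x|=\max_i|x_i|$. The Hessian matrix of a cubic form
is $\HH(\x)$, and $T(\x,\y,\z)=\y^t\HH(\x)\z$ is the associated symmetric
trilinear form. We write $\Sing G$ for the affine cone $\nabla G=\0$, and
dimensions of cones are affine dimensions. The product of the primes
dividing $r$ is $\rad(r)$, and $\EE$ denotes the mean value of a periodic
function on $\Z^{10}$.
\end{notat}

\section{Outline proof of the theorem}\label{s:outline}

On setting surplus variables equal to zero we may suppose that $n=10$. If
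Theorem~\ref{main} is false then there are forms $C_k$, of height $M_k$, with
$\Lambda_{10}(C_k)>(2M_k)^{k^2}$ for $k=1,2,\ldots$. Put $P_k=(2M_k)^k$, so
that
\begin{equation}\label{eq:seq}
2M_k=P_k^{1/k},\qquad \Lambda_{10}(C_k)>P_k^k.
\end{equation}
Fix a non-principal ultrafilter on the set of indices, and say that a
statement holds for \emph{almost all} $k$ if it holds on a member of the
ultrafilter. We shall find, for almost all $k$, a zero of $C_k$ with
$0<|\x|\le2P_k$. This contradicts \eqref{eq:seq}.

The index $k$ will normally be suppressed, and all estimates are asserted for
almost all $k$. Implied constants may depend on the sequence and on a small
fixed $\ve>0$, but not on $k$. We write $X\lesssim Y$ for
$|X|\ll P^{O(\ve)}Y$, where the constant in the exponent is independent of
$\ve$. Thus $M\lesssim1$, and a non-zero integer of size $P^{O(1)}$ has
$\lesssim1$ divisors.

By \eqref{eq:seq} the polynomial $C(X,1,0,\ldots,0)$ is an irreducible cubic.
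Its discriminant is a non-zero integer, so that its derivative at a real root
has modulus at least $(2M)^{-O(1)}$. Hence there is a real zero $\z_0$ of $C$
with $|\z_0|=1$, and a box $\B=\{|\z-\z_0|\le\varrho\}$ with
$(2M)^{-O(1)}\le\varrho\le\frac12$, such that
\begin{equation}\label{eq:box}
|C(\z)|\le\tfrac12,\qquad |\partial_1C(\z)|\ge(2M)^{-O(1)}\qquad(\z\in\B).
\end{equation}
Fix a smooth $\chi:\R\to[0,1]$, supported on $[-1,1]$ and equal to $1$ on
$[-\frac12,\frac12]$. Put $w(\z)=\prod_i\chi((z_i-z_{0,i})/\varrho)$, and let
$N(P)$ be the sum of $w(\x/P)$ over the integer zeros of $C$.

We apply Heath-Brown's form of the circle method
\cite[Theorems 1 and 2]{HB96} with $Q=P^{3/2}$. This gives
\begin{equation}\label{eq:delta}
N(P)=c_QP^7\sum_{q\le Q}\sum_{\vv\in\Z^{10}}q^{-10}S_q(\vv)I_q(\vv),
\end{equation}
where $c_Q=1+O(Q^{-1})$ and
\begin{align*}
S_q(\vv)&=\sideset{}{^*}\sum_{a\bmod q}\ \sum_{\x\bmod q}
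e_q(aC(\x)+\vv\cdot\x),\\
I_q(\vv)&=\int w(\z)h(q/Q,C(\z))e(-P\vv\cdot\z/q)\dd\z.
\end{align*}
By \cite[Lemmas 4, 5 and 9]{HB96}, the smooth function $h(x,y)$ vanishes for
$x>\max\{1,2|y|\}$, and for $0<x\le1$ and $|y|\le1$ it satisfies
\begin{equation}\label{eq:h}
\partial_y^jh(x,y)\ll_{j,N}x^{-1-j}(1+|y|/x)^{-N},\qquad
\int\chi(u)h(x,u)\dd u=1+O(x).
\end{equation}
Since $C$ is homogeneous we have $S_q(u\vv)=S_q(\vv)$ for $u$ coprime to $q$,
and $S_q(\vv)$ is multiplicative in $q$.

Let $\eta=1/1200$. The following results are proved in \S\ref{s:minor} and
\S\ref{s:major}, respectively.

\begin{pro}\label{p:minor}
We have
$$
\sum_{q\le Q}\sum_{\vv\ne\0}q^{-10}|S_q(\vv)I_q(\vv)|\lesssim P^{-\eta}.
$$
\end{pro}

\begin{pro}\label{p:major}
There are positive numbers $\mathfrak S\gtrsim1$ and $\mathfrak I\gtrsim1$
such that
$$
\sum_{q\le Q}q^{-10}S_q(\0)I_q(\0)-\mathfrak S\mathfrak I\lesssim Q^{-1/4}.
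$$
\end{pro}

If $\ve$ is small enough, these estimates and \eqref{eq:delta} show that
$N(P)>0$ for almost all $k$. Every $\x\in P\B$ has $0<|\x|\le2P$, and so
Theorem~\ref{main} follows.

\section{Geometric considerations}\label{s:geom}

In this section $K$ is any subfield of $\CC$, and $C$ is a cubic form over
$K$ in ten variables which is \emph{anisotropic}, meaning that it has no
non-trivial zero over $K$. All varieties are complex.

\begin{lemma}\label{l:kempf}
Let $G$ be an anisotropic cubic form over $K$ in $m$ variables. Attach
rational weights $w_i$ to a basis $\mathbf e_1,\ldots,\mathbf e_m$ of
$\CC^m$, in such a way that $T(\mathbf e_i,\mathbf e_j,\mathbf e_l)=0$
whenever $w_i+w_j+w_l<0$. Then $\sum w_i\ge0$.
\end{lemma}

\begin{proof}
If not, subtracting the mean weight and clearing denominators gives a
one-parameter subgroup of $\mathrm{SL}_m(\CC)$ under which $G$ tends to $0$.
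By Kempf's theorem \cite[Corollary 4.3]{kempf} there is such a subgroup
defined over $K$. It has a $K$-rational eigenvector of non-positive weight,
and this is a zero of $G$.
\end{proof}

We also need an observation of Davenport \cite{dav}. Let $\x$ be a general
point of an irreducible cone $Y$, let $U$ be the tangent space to $Y$ at
$\x$, and let $N=\ker\HH(\x)$. Then $\x\in U$ and
\begin{equation}\label{eq:tan}
T(\x,N,\cdot)=0,\qquad T(U,N,N)=0.
\end{equation}
Indeed, the kernels form a vector bundle on $Y$ near $\x$. On differentiating
$\HH(\x)\y=\0$ in a direction $\uu\in U$ we see that $\HH(\uu)N$ lies in the
image of $\HH(\x)$, which is orthogonal to $N$. Note also that $U\subseteq N$
if the gradient vanishes on $Y$.

\begin{lemma}\label{l:dim}
\begin{enumerate}
\item[(i)] If $G$ is as in Lemma~\ref{l:kempf} and $\Sing G\ne\{\0\}$, then
$\dim\Sing G\le\frac23m-1$. In particular $\dim\Sing C\le5$.
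\item[(ii)] For the form $C$, the variety $\{(\x,\y):\HH(\x)\y=\0\}$ has
dimension at most $12$.
\item[(iii)] The Zariski closure $Y_\rho$ of
$\{\x\in K^{10}:\rank\HH(\x)\le\rho\}$ has dimension at most $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), let $Y$ be a component of $\Sing G$ of dimension $u\ge1$. Give weight
$-4$ to $\x$, weight $-1$ to the rest of a basis of $U$, and weight $2$ to a
complement of $U$. This is permissible by \eqref{eq:tan}, whence
$-4-(u-1)+2(m-u)\ge0$.

For (ii), let $(\x,\y)$ be a general point on a component of dimension at
least $13$, and let $Y$ be the closure of its first projection. Then
$\dim U+\dim N\ge13$. Give weight $-2$ to $U\cap N$, weights $1$ and $0$ to
complements of $U\cap N$ in $U$ and $N$ respectively, and weight $4$ to a
complement of $U+N$. This is permissible by \eqref{eq:tan}, and the total
weight is
$$
10-3(\dim U+\dim N-10)-\dim N/(U\cap N)\le1-\dim N/(U\cap N).
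$$
We take $\x$ as one of the basis vectors. If $\x\in N$ then
$Y\subseteq\Sing C$ and $U\subseteq N$. The weight of $\x$ can then be lowered
from $-2$ to $-4$, contrary to Lemma~\ref{l:kempf}. Thus $\x\notin N$. Its
weight can now be lowered from $1$ to $0$, and even to $-\frac12$ if
$C(\x)=0$. It follows that $N\subseteq U$ and $C(\x)\ne0$. By \eqref{eq:tan}
we then have $C(\y)=0$. On reversing the r\^oles of $\x$ and $\y$ we reach a
contradiction.

For (iii), the $K$-points are dense in each component $Y$ of $Y_\rho$, so
that $Y$ is defined over $K$ and we may take $\x\in K^{10}$. Then $U\cap N$
is defined over $K$ and $C$ vanishes on it. Hence $U\cap N=\{\0\}$ and
$\dim Y\le\rho$.
\end{proof}

For $\vv\in\CC^{10}\setminus\{\0\}$ we put
$\Sigma_\vv=\Sing(C|_{\vv^\perp})$.

\begin{lemma}\label{l:section}
The cone $\Sigma_\vv$ has dimension at most $5$, and contains no linear space
of dimension $5$.
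\end{lemma}

\begin{proof}
We apply Lemma~\ref{l:kempf} to $C$ three times. If $\Sigma_\vv$ contained a
$5$-dimensional space $U$, we could attach weights $-2,1,4$ to the steps of
the flag $U\subset\vv^\perp\subset\CC^{10}$, with total $-2$. If $C$ vanished
on a $7$-dimensional space, the weights $-1,2$ would give total $-1$. If
$C|_{\vv^\perp}$ were invariant under translation by a $3$-dimensional space
$U$, the weights $-1,0,2$ on $U\subset\vv^\perp\subset\CC^{10}$ would give
total $-1$. So none of these occurs. In particular $C|_{\vv^\perp}$ has at
least $7$ independent first partial derivatives.

Suppose that $\Sigma_\vv$ has a component $Y$ of dimension at least $6$, with
linear span $U$. Then $Y\ne U$, so that $7\le\dim U\le9$. By Castelnuovo's
classical bound, an irreducible non-degenerate projective variety of
codimension $c$ lies on at most $\binom{c+1}2$ independent quadrics. If
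$\dim U=9$ this allows only $6$ independent derivatives, which is too few. If
$\dim U\le8$ it shows that $C|_U$, which is non-zero, can be written in at
most three variables. But then $\Sing(C|_U)$ is a finite union of proper
subspaces of $U$, and cannot contain $Y$.
\end{proof}

We now define the stratification. Consider for the moment any cubic form in
ten variables, and any vector $\vv\ne\0$, over an algebraically closed field
of characteristic different from $2$. Let $X\subseteq\PP^9$ be the zero locus
of the form, let $\Pi$ be the hyperplane $\vv\cdot\x=0$, and put
$X_\vv=X\cap\Pi$. The class of $\Pi$ gives a morphism
$\Q_{2,\Pi}(-1)[-2]\to\Q_{2,\PP^9}$ of $2$-adic complexes. Tensoring with
$\Q_{2,X}$ we obtain Gysin maps
\begin{equation}\label{eq:gysin}
H^{i-2}(X_\vv,\Q_2)(-1)\longrightarrow H^i(X,\Q_2).
\end{equation}
Let $\delta(C,\vv)$ be the least integer $\delta\ge0$ such that
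\eqref{eq:gysin} is bijective for all $i\ge10+\delta$, and such that
\begin{equation}\label{eq:crit}
\{(a,\x):a\ne0,\ C(\x)=0,\ a\nabla C(\x)+\vv=\0\}
\end{equation}
has dimension at most $\delta$. The construction can be made in the universal
family of pairs $(C,\vv)$ over $\Z[\frac12]$. By proper base change and the
constructibility of higher direct images, $\delta$ is a constructible function
on the parameter scheme, and the Betti numbers in \eqref{eq:gysin} are
bounded. Clearly $\delta$ is unchanged when $\vv$ is scaled.

Returning to our anisotropic form, let $Z_j$ be the Zariski closure of
$\{\0\}\cup\{\vv:\delta(C,\vv)\ge j\}$. This cone is defined over the field
generated by the coefficients of $C$. Let $W_j$ be the Zariski closure of
$Z_j(K)$.

\begin{lemma}\label{l:strata}
We have $Z_6=\{\0\}$, and $Z_3,Z_4,Z_5$ have codimension at least $3,4,6$,
respectively. Furthermore
$$
\codim W_j\ge\tfrac32(j+1)\qquad(1\le j\le5).
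$$
\end{lemma}

\begin{proof}
The hypersurface $X$ is integral, by Lemma~\ref{l:dim}(i). Fix an algebraic
Whitney stratification of $X$ in which the smooth locus is a stratum. Let
$\Gamma_\vv$ be the cone, containing $\0$, over the points of $X_\vv$ at which
$\Pi$ is not transverse to the stratum. Then $\Gamma_\vv\subseteq\Sigma_\vv$.
By Whitney's condition (a) the union of the conormal bundles of the strata is
closed, so that $\Gamma_\vv$ is closed and $\dim\Gamma_\vv$ is upper
semicontinuous in $\vv\neq\0$.

We claim that $\delta(C,\vv)\le g$, where $g=\dim\Gamma_\vv$. The set
\eqref{eq:crit} projects injectively to $\Gamma_\vv$, so only
\eqref{eq:gysin} needs attention, and we may use the complex topology. The
complex $\mathcal K=\Q_X[8]$ lies in ${}^pD^{\le0}(\PP^9)$. Let $\iota$ and
$\jmath$ be the inclusions of $\Pi$ and of its affine complement. For $i=l+8$
the Gysin map is the composite
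$$
H^l(\Pi,\iota^*\mathcal K[-2])\to H^l(\Pi,\iota^!\mathcal K)
\to H^l(\PP^9,\mathcal K).
$$
Artin's theorem \cite[4.1.1]{BBD} says that direct images under affine
morphisms preserve ${}^pD^{\le0}$. Hence the second map is bijective for
$l\ge2$. Moreover, the triangle
$\iota^!\mathcal K\to\iota^*\mathcal K\to\iota^*R\jmath_*\jmath^*\mathcal K$
shows that $\iota^!\mathcal K\in{}^pD^{\le1}$. The mapping cone $\mathcal C$
of $\iota^*\mathcal K[-2]\to\iota^!\mathcal K$ therefore lies in
${}^pD^{\le1}$. Near a point of transversality $X$ is the product of $X_\vv$
with a disc, by Thom's first isotopy lemma \cite[Part I, \S1.5]{GM}, and there
$\mathcal C$ vanishes. Thus the support of $\mathcal H^b(\mathcal C)$ has
dimension at most $\min\{1-b,g-1\}$. If $H^a(\Pi,\mathcal H^b(\mathcal C))\ne0$
we deduce that $a\le(1-b)+(g-1)$. Hence $H^l(\Pi,\mathcal C)=0$ for $l>g$, and
the first map is bijective for $l\ge g+2$. This proves the claim. By
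semicontinuity, $\dim\Gamma_\vv\ge j$ for every non-zero $\vv\in Z_j$.

Now let $W\ne\{\0\}$ be an irreducible cone in $Z_j$. Let $\vv$ be a general
point of $W$, and let $U$ be the annihilator of the tangent space to $W$ at
$\vv$. Then $\dim U=\codim W$ and $U\subseteq\vv^\perp$. We shall show that
$\Gamma_\vv\subseteq U$. Partition the set of pairs $(\x,\vv')$ with
$\vv'\in W\setminus\{\0\}$ and $\x\in\Gamma_{\vv'}\setminus\{\0\}$ into
finitely many smooth varieties, on each of which $\x$ stays over one stratum.
By generic smoothness, at any point $(\x,\vv)$ above the general point $\vv$,
each tangent vector $\dot\vv$ to $W$ lifts to a tangent vector
$(\dot\x,\dot\vv)$. Differentiating the identity $\vv\cdot\x=0$ gives
$\dot\vv\cdot\x=-\vv\cdot\dot\x$, and this is zero by the definition of
$\Gamma_\vv$. So $\x\in U$, and we conclude that
\begin{equation}\label{eq:conormal}
\dim(U\cap\Sigma_\vv)\ge j.
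\end{equation}
In particular $\codim W\ge j$. By Lemma~\ref{l:section} we must have $j\le5$,
and $\codim W\ge6$ if $j=5$.

Finally, suppose that $W$ is a component of $W_j$. Then $W$ is defined over
$K$ and we may take $\vv\in K^{10}$. Hence $U$ is defined over $K$ and $C|_U$
is anisotropic. Since $U\cap\Sigma_\vv\subseteq\Sing(C|_U)$, it follows from
\eqref{eq:conormal} and Lemma~\ref{l:dim}(i) that $j\le\frac23\dim U-1$, as
required.
\end{proof}

\section{The complete exponential sums}\label{s:sums}

We return to the sequence \eqref{eq:seq}, and identify sequences that agree
for almost all $k$. Let $\OO$ be the ring of integer sequences of size
$P_k^{O(1)}$. Let $\OO_0$ be the subring of those which, for each $\sigma>0$,
have modulus at most $P_k^\sigma$ for almost all $k$. These are integral
domains containing $\Z$. The fraction field $K$ of $\OO$ has at most the
cardinality of the continuum, and we embed it in $\CC$. By \eqref{eq:seq} the
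sequence $(C_k)$ defines a form with coefficients in $\OO_0$ which is
anisotropic over $K$. Thus \S\ref{s:geom} applies to it.

For $1\le j\le5$ choose finitely many forms over $\OO_0$ defining $Z_j$,
including those for $Z_{j-1}$ among them. Their $k$th terms define cones over
$\Z$, which we again call $Z_j$, and $Z_0$ is the whole space. For
$\vv\in\Z^{10}$ let $j(\vv)$ be the largest $j\le5$ with $\vv\in Z_j(\Z)$, and
let $j_p(\vv)$ be the largest $j\le5$ such that $\vv$ lies on $Z_j$ modulo
$p$. Put
$$
(\gamma_3,\gamma_4,\gamma_5)=(2,3,5).
$$

\begin{lemma}\label{l:spec}
There are positive integers $\Delta\lesssim1$ and $\Delta'\le P^{O(1)}$, with
$\Delta$ even, for which the following hold.
\begin{enumerate}
\item[(i)] Let $p\nmid\Delta$. The bounds $5$ and $12$ of Lemma~\ref{l:dim}
hold for $C$ modulo $p$, and $\#Z_j(\F_p)\ll p^{9-\gamma_j}$ for $j=3,4,5$. If
$p\nmid\vv$ then $\delta(C\bmod p,\vv\bmod p)\le j_p(\vv)$.
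\item[(ii)] Let $j\in\{3,4,5\}$ and $l=9-\gamma_j$. There are fixed
independent integral linear forms $u_1,\ldots,u_{10}$ in $\vv$, such that the
ideal of $Z_j$ contains integral polynomials $F_i(u_1,\ldots,u_l,u_i)$ for
$l<i\le10$. These have bounded degree and coefficients $\lesssim1$. Each $F_i$
has positive degree in $u_i$, with leading coefficient a divisor of $\Delta$.
\item[(iii)] For $1\le B\le2P$ there are $O(B^\rho)$ vectors $\h\in\Z^{10}$
with $|\h|\le B$ and $\rank\HH(\h)\le\rho$.
\item[(iv)] For $1\le j\le5$, the points $\vv\in Z_j(\Z)$ with $|\vv|\le P$
occupy $O(\ell^{10-3(j+1)/2})$ classes modulo any prime $\ell\nmid\Delta'$. At
most $O(B^7)$ of them lie in any product of ten sets of cardinality at most
$B$.
\end{enumerate}
\end{lemma}

\begin{proof}
A finitely generated subring $R\subset\OO$ is finitely presented. Hence, for
almost all $k$, taking the $k$th terms of the generators defines a
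homomorphism $R\to\Z$, which does not annihilate a prescribed non-zero
element. By Chevalley's theorem, a constructible condition which holds at the
generic point of $\Spec R$ holds wherever some non-zero element of $R$ is
invertible. Bounds for the dimension of fibres are conditions of this kind.
So is the inclusion of the constructible set $\{\delta\ge j\}$ in $Z_j$, and
so is the emptiness of $\{\delta\ge6\}$. For (i) we can take $R\subset\OO_0$,
whence $\Delta\lesssim1$. For (ii) we apply Noether normalisation over the
fraction field of $\OO_0$, with a general rational projection, and clear
denominators.

For (iii) and (iv) we specialise equations for $Y_\rho$ and $W_j$ in the same
way, now with $R\subset\OO$. For almost all $k$, all the integer points in
question lie on the specialised varieties. Otherwise a sequence of exceptions
would define a point of $K^{10}$ violating the definition of $Y_\rho$ or
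$W_j$. Finally, over any field, a variety of dimension $d$ defined by
equations of bounded degree has $O(B^d)$ points in a product of sets of
cardinality at most $B$. This gives all the counting statements.
\end{proof}

For cube-free $d$ we put
$$
\lambda_d(\vv)=\prod_{p^i\|d,\ p\nmid\Delta}p^{\,ij_p(\vv)/2}.
$$

\begin{lemma}\label{l:cubefree}
Let $d\le P^3$ be cube-free. If no prime factor of $d$ divides $\vv$ then
$S_d(\vv)\lesssim d^{11/2}\lambda_d(\vv)$. If $\rad(d)\mid\vv$ then
$S_d(\vv)\lesssim d^{17/2}$.
\end{lemma}

\begin{proof}
The primes dividing $\Delta$ contribute at most $\Delta^{22}\lesssim1$. Let
$p\nmid\Delta$. If $p\nmid\vv$ then
$$
S_p(\vv)=p\big(1+p\#X_\vv(\F_p)-\#X(\F_p)\big).
$$
In the trace formula the terms of degree $i\ge10+j_p(\vv)$ cancel, by
\eqref{eq:gysin}. By Deligne \cite[3.3.4]{deligne}, the Frobenius eigenvalues
on both sides of \eqref{eq:gysin} have modulus at most $p^{i/2}$. Hence
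$S_p(\vv)\ll p^{(11+j_p(\vv))/2}$. Next, a cubic hypersurface in $\PP^9$ whose
singular locus has projective dimension at most $4$ has
$\#\PP^8(\F_p)+O(p^{13/2})$ points over $\F_p$, by Hooley \cite{hooley}. Thus
$S_p(\0)\ll p^{17/2}$.

For the modulus $p^2$ we sum first over the lifts of $a$ and $\x$ from their
classes modulo $p$. This bounds $|S_{p^2}(\vv)|$ by $p^{11}$ times the number
of $\F_p$-points on \eqref{eq:crit}. That number is $O(p^{j_p(\vv)})$ if
$p\nmid\vv$, and $O(p^6)$ otherwise.
\end{proof}

We write any cube-full $r$ as $r=c^2m$ with $m$ square-free, so that $m\mid c$.
Let $N_m(\x)$ be the number of $\y$ modulo $m$ with $m\mid\HH(\x)\y$, and put
$$
\omega(\x)=1_{c\mid C(\x)}N_m(\x)^{1/2}.
$$
The next bound is standard (compare \cite{HB10}).

\begin{lemma}\label{l:cubefull}
For cube-full $r$ we have
$$
|S_r(\vv)|\le\frac{r^6}{c}\sideset{}{^*}\sum_{a\bmod c}\
\sum_{\substack{\x\bmod c\\ c\mid a\nabla C(\x)+\vv}}\omega(\x).
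$$
\end{lemma}

\begin{proof}
On translating $a$ by multiples of $r/c$ we see that only those $\x$ with
$c\mid C(\x)$ contribute. Fix $a$ and consider a class $\x+c\y$. Up to a
constant the phase is
$c\,\y\cdot(a\nabla C(\x)+\vv)+c^2a\,\x\cdot\nabla C(\y)$ modulo $r$. The sum
over $\y$ vanishes unless $c\mid a\nabla C(\x)+\vv$. It is then $c^{10}$ times
a quadratic sum modulo $m$, of modulus at most $m^5N_m(\x)^{1/2}$.
\end{proof}

Suppose that $\HH(\h)$ has rank $\rho$, and let $d(\h)$ be the greatest common
divisor of its minors of order $\rho$. The Smith normal form shows that
\begin{equation}\label{eq:smith}
q^{-10}N_q(\h)\le d(\h)q^{-\rho}
\end{equation}
for every $q$. Put $A(q)=q^{-10}S_q(\0)$. If $q=dr$, with $d$ cube-free, $r$
cube-full and $\gcd(d,r)=1$, put $A^*(q)=d^{-3/2}r^{-2/3}$. Note that
\begin{equation}\label{eq:conv}
\sum_{q\ge1}q^{1/4}A^*(q)<\infty.
\end{equation}

\begin{lemma}\label{l:zero}
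For $q\le P^3$ we have $A(q)\lesssim A^*(q)$ and
$\EE\,1_{q\mid C(\x)}\lesssim q^{-1}$.
\end{lemma}

\begin{proof}
We use van der Corput's inequality, as in \cite{HB14}, with shifts of size
$B=\lceil q^{1/3}\rceil$. The differenced sums are quadratic. For $a$ coprime
to $q$, \eqref{eq:smith} and Lemma~\ref{l:spec}(iii) give
$$
|\EE\,e_q(aC(\x))|^2\ll B^{-10}\sum_{|\h|\le B}
\Big(\frac{N_q(\h)}{q^{10}}\Big)^{1/2}
\lesssim B^{-10}\sum_{\rho=0}^{10}B^\rho\Big(\frac Bq\Big)^{\rho/2}
\ll q^{-10/3}.
$$
Hence $A(q)\lesssim q^{-2/3}$. We use this for $r$, and Lemma~\ref{l:cubefree}
for $d$. The second claim follows from the identity
$q\,\EE\,1_{q\mid C(\x)}=\sum_{q'\mid q}A(q')$.
\end{proof}

\section{The non-zero frequencies}\label{s:minor}

In this section we prove Proposition~\ref{p:minor}. We call a quantity
negligible if it is $O_N(P^{-N})$ for every $N$. By \eqref{eq:h} and repeated
integration by parts, the terms with $|\vv|>P^{1/2+\ve}$ have a negligible sum.
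We divide the others into dyadic blocks $R/2<q\le R$ and $V_1/2<|\vv|\le V_1$,
with $R,V_1\ge1$, and put
$$
t=1+PV_1/R,\qquad V=Rt/P.
$$
Then $P\le Rt\ll P^\ve Q$, whence $V\lesssim(Rt)^{1/3}$. Define
$$
J(\theta,V;\vv)=\meas\big\{\z\in\B:|C(\z)|\le P^{3\ve}t^{-1/2},\
|\theta\nabla C(\z)-t\vv/V|\le P^{3\ve}t^{1/2}\big\}.
$$

\begin{lemma}\label{l:int}
Throughout a block we have, up to a negligible error,
$$
I_q(\vv)\ll\int_\Theta J(\theta,V;\vv)\dd\theta,
$$
where $\Theta\subset\R$ depends only on the block, and every
$\theta\in\Theta$ satisfies
\begin{equation}\label{eq:theta}
|\theta|\lesssim t\lesssim1+|\theta|.
\end{equation}
\end{lemma}

\begin{proof}
Put $\uu=P\vv/q$, so that $1+|\uu|\asymp t$. Since $q/Q\ll P^\ve/t$,
\eqref{eq:h} allows us to replace $w(\z)$ by
$w_1(\z)=w(\z)\chi(P^{-2\ve}t^{1/2}C(\z))$. By \eqref{eq:h} again, the Fourier
transform of $\chi(\cdot)h(q/Q,\cdot)$ is $O((1+q|\theta|/Q)^{-2})$. By Fourier
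inversion it therefore suffices to examine
$$
\int w_1(\z)e(\theta C(\z)-\uu\cdot\z)\dd\z.
$$
If $|\theta|>P^\ve t$ this is negligible, by \eqref{eq:box} and integration by
parts in $z_1$. Otherwise we use a smooth partition of unity into boxes of side
$P^{-\ve}t^{-1/2}$. After rescaling such a box, the amplitude has bounded
derivatives and the phase has bounded derivatives of order two or more. Its
contribution is thus negligible unless
$|\theta\nabla C(\z)-\uu|\ll P^{2\ve}t^{1/2}$ on it. This condition forces
$t\lesssim|\theta|+t^{1/2}$, and hence \eqref{eq:theta}. We estimate the
remaining boxes trivially, and take $\theta q/R$ as the new variable of
integration.
\end{proof}

The heart of the matter is the following average. Let $D,t\ge1$ and let
$r=c^2m$ be cube-full, with $Drt\le P^2$. Let $a$ be coprime to $c$, let
$\theta$ satisfy \eqref{eq:theta}, and let $0<V\lesssim(Drt)^{1/3}$. Put
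$$
\mu(\vv)=J(\theta,V;\vv)\,\EE\big(\omega(\x)1_{c\mid a\nabla C(\x)+\vv}\big),
\qquad
\A(\vv)=\frac1D\sum_{\substack{d\le D\text{ cube-free}\\ \gcd(d,r)=1}}
\lambda_d(\vv).
$$
Note that $\mu$ is supported on $|\vv|\lesssim V$, and so on $|\vv|\le P$.
Finally, put
$$
L=\frac{(Drt)^{1/3}}{ct^{1/2}},\qquad \Omega=\frac{(rt)^{2/3}}{\rad(r)}.
$$

\begin{pro}\label{p:key}
Under these assumptions we have
$$
L^{-10}\sum_{\vv\in\Z^{10}}\mu(\vv)\A(\vv)\lesssim D^{1/6}\,\Omega\,(Drt)^{-\eta}.
$$
\end{pro}

Let us deduce Proposition~\ref{p:minor}. In a given block write $q=fdr$ with
pairwise coprime factors, where $r$ is cube-full, $fd$ is cube-free, and $f$
collects the primes of $fd$ which divide $\vv$. Put $g=\rad(f)$, $\vv=g\vv'$
and $D=R/(fr)$. Then $S_{dr}(\vv)=S_{dr}(\vv')$ and
$J(\theta,V;\vv)=J(\theta,V/g;\vv')$. Since $g^3\ge f$ we have
$V/g\lesssim(Drt)^{1/3}$. By Lemmas~\ref{l:cubefree}, \ref{l:cubefull} and
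\ref{l:int}, the block contributes
$$
\lesssim\sum_{f,r}f^{-3/2}D^{-7/2}r^{-4}c^{10}t\,
\sup_{a,\theta}\sum_{\vv'}\mu(\vv')\A(\vv'),
$$
where $\mu$ is formed with $V/g$. As $c^{10}L^{10}=(Drt)^{10/3}t^{-5}$,
Proposition~\ref{p:key} shows that this is
$$
\lesssim\sum_{f,r\le R}f^{-3/2}\rad(r)^{-1}(Rt/f)^{-\eta}\lesssim P^{-\eta}.
$$
Here we have used the familiar bound $\sum_{r\le R}\rad(r)^{-1}\ll R^\ve$.
There are $O(\log^2P)$ blocks, and Proposition~\ref{p:minor} follows.

To prove Proposition~\ref{p:key} we study $\A$ and $\mu$ separately. By a
\emph{progression} of modulus $c'$ and length $B\ge1$ we mean a set
$\{\vv_0+c'\y:\y\in\Z^{10},\ |\y|\le B\}$, with $\vv_0\in\Z^{10}$.

\begin{lemma}\label{l:sieve}
For $|\vv|\le P$ we have $\A(\vv)\lesssim D^{\max\{j(\vv),3\}/2}$. If
$\mathcal P$ is a progression of modulus $c$ and length $B\ll P$, then
$$
\sum_{\substack{\vv\in\mathcal P,\ |\vv|\le P\\ j(\vv)\le1}}\A(\vv)
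\lesssim B^{10}(1+D^{1/3}/B)^5.
$$
\end{lemma}

\begin{proof}
Let $s=j(\vv)$. The case $s=5$ is trivial. Otherwise some defining form of
$Z_{s+1}$ takes a non-zero value at $\vv$, and this value is divisible by every
prime with $j_p(\vv)>s$. For $j>s$ let $f_j$ be the part of $d$ composed of
primes $p\nmid\Delta$ with $j_p(\vv)=j$. There are $\lesssim1$ possibilities
for $f=\prod f_j$. Summing over $d/f$, we find that
\begin{equation}\label{eq:Av}
\A(\vv)\lesssim(D/f)^{s/2}\prod_{j>s}f_j^{j/2-1}
\end{equation}
for one of them. This proves the first claim.

Suppose that $s\le1$. Let $U_j$ be the largest power of $2$ not exceeding
$f_j^{1/3}$, for $j=3,4,5$, and let $U_2$ be the largest not exceeding
$(D/f)^{s/3}$. Then $U_2U_3U_4U_5\le D^{1/3}$. With $\gamma_2=2$,
\eqref{eq:Av} gives $\A(\vv)\lesssim\prod_{j=2}^5U_j^{\gamma_j}$. There are
$\lesssim1$ choices for the $U_j$, which we now fix.

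For $2\le j\le5$ and a progression of modulus $c'$ and length $B\ll P$,
consider the points $|\vv|\le P$ in it with the following two properties.
First, $\vv\in Z_1(\Z)$ if $U_2>1$. Secondly, there are pairwise coprime
square-free integers $g_i\ge U_i$ for $3\le i\le j$, all coprime to
$c'\Delta$, such that $\vv$ lies on $Z_i$ modulo $g_i$. We claim that the
number of these points is
\begin{equation}\label{eq:sieve}
\lesssim B^{10}\Big(1+\frac{U_2\cdots U_j}{B}\Big)^{\gamma_j}
\prod_{i=2}^jU_i^{-\gamma_i}.
\end{equation}
The lemma follows from the case $j=5$, on taking $g_i=\rad(f_i)$.

For $j=2$ the claim is a consequence of Lemma~\ref{l:spec}(iv). Let $j\ge3$
and argue by induction. A given $g_j=g\le B$ confines $\vv$ to
$\lesssim g^{9-\gamma_j}$ progressions of modulus $c'g$ and length $2B/g$.
Since $\gamma_{j-1}\le\gamma_j$, these values of $g$ contribute
$$
\lesssim B^{10}\prod_{i<j}U_i^{-\gamma_i}\sum_{U_j\le g\le B}
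g^{-1-\gamma_j}\Big(1+\frac{gU_2\cdots U_{j-1}}B\Big)^{\gamma_j},
$$
which is acceptable.

For $g_j>B$ we use Lemma~\ref{l:spec}(ii). Each $u_i$ lies in an arithmetic
progression of difference $c'$ with $O(B)$ terms. There are $O(B^l)$ points at
which every $F_i$ vanishes. If some $F_i$ does not vanish, we choose
$u_1,\ldots,u_l,u_i$ in $O(B^{l+1})$ ways, and then $g_j\mid F_i$ in
$\lesssim1$ ways. Every other coordinate has $\lesssim1$ possible values
modulo $g_j$, and hence $\lesssim1$ possible values, since $g_j>B$ is coprime
to $c'$. The total is $\lesssim B^{10-\gamma_j}$. This is also acceptable for
\eqref{eq:sieve}, because $\gamma_i\le\gamma_j$ for $i\le j$.
\end{proof}

Given $x\ge1$ and a non-zero integer of size $P^{O(1)}$, there is a prime
$\ell\in[x,P^\ve x]$ not dividing that integer. Now the value of $\mu$ is
unchanged if $(a,V,\vv)$ is replaced by $(\ell a,\ell V,\ell\vv)$ with
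$\ell\nmid c$, and $\A(\ell\vv)\ge\A(\vv)$ since the $Z_j$ are cones. In
proving Proposition~\ref{p:key} we may therefore assume that
$$
(Drt)^{1/3}\le V\lesssim(Drt)^{1/3}.
$$
The last condition in the definition of $J$ then reads
\begin{equation}\label{eq:V0}
|\vv-t^{-1}\theta V\nabla C(\z)|\le V_0,\qquad V_0=P^{3\ve}Vt^{-1/2},
\end{equation}
where $cL\le V_0\lesssim cL$. We put $\nu=L^{-10}\mu$, and regard it as a
measure on $\Z^{10}$.

\begin{lemma}\label{l:poisson}
Let $m'\mid c$, and let $F\ge\omega$ be a function on $\Z^{10}$ of period
$m'$. Let $\ell\lesssim D^{1/3}$ be a positive integer coprime to $c$. Then
every residue class modulo $\ell$ has $\nu$-measure
$$
\lesssim\ell^{-10}\bigg(\EE F+(\EE F^2)^{1/2}\sum_{\rho=1}^{10}
\Big(\frac{\ell^3m'}{Dm}\Big)^{\rho/2}\bigg).
$$
\end{lemma}

\begin{proof}
We majorise $\omega$ by $F$, the indicator function of $\B$ by a multiple of
$\exp(-\pi\z\cdot\z)$, and the condition \eqref{eq:V0} by a non-negative
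Schwartz function whose Fourier transform, before scaling by $V_0$, is
supported in the unit box. For given $\x$ the vector $\vv$ lies in one class
modulo $c\ell$. Put $B=c\ell/V_0$, so that $B\le\ell/L\lesssim B$ and $B\le P$.
By Poisson summation in $\vv$, the $\mu$-measure of our class is
$$
\ll B^{-10}\sum_{|\h|\le B}|G(\h)G_\infty(\h)|,
$$
where
\begin{align*}
G(\h)&=\EE\,F(\x)e_c(a'\h\cdot\nabla C(\x)),\\
G_\infty(\h)&=\int\exp(-\pi\z\cdot\z)\,e(\beta\,\h\cdot\nabla C(\z))\dd\z.
\end{align*}
Here $a'$ is coprime to $c$ and $|\beta|=P^{-3\ve}|\theta|/(t^{1/2}B)$. The
term $\h=\0$ is $\EE F$.

Let $\h\ne\0$. Then $C(\h)\neq0$, so that $\HH(\h)$ has rank $\rho\ge1$. The
quadratic form $\h\cdot\nabla C(\x)$ has Hessian matrix $\HH(\h)$. We apply
Cauchy's inequality over the classes of $\x$ modulo $m'$, expand the square,
and write the two variables as $\x$ and $\x+m'\y$. The mean over $\x$ vanishes
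unless $c/m'$ divides $\HH(\h)\y$. Thus \eqref{eq:smith} yields
$$
|G(\h)|^2\le(\EE F^2)\,d(\h)(m'/c)^\rho.
$$
Let $\sigma_1,\ldots,\sigma_\rho$ be the non-zero eigenvalues of $\HH(\h)$. We
have $\sigma_i\lesssim B$, so that
$1+|\beta\sigma_i|\gtrsim t^{1/2}|\sigma_i|/B$ by \eqref{eq:theta}. Hence
$$
|G_\infty(\h)|^2=\prod_{i}(1+\beta^2\sigma_i^2)^{-1/2}
\lesssim\frac{(B/t^{1/2})^\rho}{|\sigma_1\cdots\sigma_\rho|}.
$$
But $\sigma_1\cdots\sigma_\rho$ is the sum of the principal minors of order
$\rho$, and so is a non-zero multiple of $d(\h)$. By Lemma~\ref{l:spec}(iii)
the vectors of rank $\rho$ therefore contribute
$$
\lesssim(\EE F^2)^{1/2}\Big(\frac{B^3m'}{ct^{1/2}}\Big)^{\rho/2}
$$
to the sum over $\h$. It remains to note that $L^3ct^{1/2}=Dm$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:key}]
Let $b$ be the product of the primes which divide $r$ to an even power, so
that $\rad(r)=bm$ and $b^2m\mid c$. Put $\Xi=(ct^{1/2}/m)^{1/3}\ge1$. Then
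\begin{equation}\label{eq:rel}
rt=\Xi^6m^3,\quad L=\frac{D^{1/3}}{\Xi},\quad b^2\le\Xi^3,\quad
\Omega=\frac{m\Xi^4}b\ge m\Xi^{5/2}.
\end{equation}
We set $Y=D^{1/6}\Xi^{1/2}$, and write $\mathcal S=\sum_\vv\nu(\vv)\A(\vv)$.

Lemma~\ref{l:spec}(i) gives $\EE N_m\lesssim m^2$. Write $c=c_0c_1$, where
$c_0\ge b^2$ is the part of $c$ composed of primes dividing $b$. By
Lemma~\ref{l:zero}, with Cauchy's inequality for the modulus $c_1$, we have
$$
\EE\omega\lesssim c_0^{-1}c_1^{-1/2}m\le mb^{-1}c^{-1/2}.
$$
By \eqref{eq:box}, the points $\z\in\B$ with $|C(\z)|\le P^{3\ve}t^{-1/2}$ have
measure $\lesssim t^{-1/2}$. The product of these two bounds is at most$\Omega\,\Xi^{-11/2}m^{-1/2}$. For fixed $\x$ and $\z$, the vectors counted by
$\mu$ lie in $\lesssim1$ progressions $\mathcal P$ of modulus $c$ and length
$1+L$. Hence
\begin{equation}\label{eq:per}
\sum_\vv\nu(\vv)\Phi(\vv)\lesssim
\frac{\Omega}{\Xi^{11/2}m^{1/2}L^{10}}\,
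\sup_{\mathcal P}\sum_{\vv\in\mathcal P,\ |\vv|\le P}\Phi(\vv)
\end{equation}
for every function $\Phi\ge0$. Since $\A(\vv)\le D^{5/2}$ and $1/L\le\Xi$, a
first consequence is that
\begin{equation}\label{eq:first}
\mathcal S\lesssim\Omega D^{5/2}\Xi^{9/2}m^{-1/2}
\le D^{1/6}\Omega\,Y^{14}m^{-1/2}.
\end{equation}
We shall also prove that
\begin{equation}\label{eq:second}
\mathcal S\lesssim D^{1/6}\Omega\,Y^{-1/11}.
\end{equation}
Note that $Drt\le Y^{12}m^3$. If $m\le Y^{30}$ then \eqref{eq:second} saves
$(Drt)^{1/1122}$, and otherwise \eqref{eq:first} saves $(Drt)^{1/102}$. So
these two estimates suffice.

Consider first the vectors with $j(\vv)=s\ge2$. Apply Lemma~\ref{l:poisson}
with $F=N_m^{1/2}$, $m'=m$ and a prime $\ell\nmid c\Delta'$ such that
$D^{1/3}\le\ell\lesssim D^{1/3}$. Each class has measure
$\lesssim m\ell^{-10}$. By Lemma~\ref{l:spec}(iv) our vectors therefore have
measure $\lesssim mD^{-(s+1)/2}$. By Lemma~\ref{l:sieve} and \eqref{eq:rel},
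their contribution to $\mathcal S$ is
$$
\lesssim m\le\Omega\,\Xi^{-5/2}\le D^{1/6}\Omega\,Y^{-1}.
$$

Let $\mathcal S_1$ be the contribution from $j(\vv)\le1$. Combining
\eqref{eq:per} with Lemma~\ref{l:sieve}, we obtain
$$
\mathcal S_1\lesssim\Omega\,\Xi^{-1/2}(1+1/L)^{10}
=D^{1/6}\Omega\,Y^{-1}(1+1/L)^{10}.
$$
This is enough when $L\ge Y^{-1/11}$. It remains to show that
$\mathcal S_1\lesssim D^{1/6}\Omega L$ when $L\le1$. As
$\A(\vv)\lesssim D^{3/2}$ in $\mathcal S_1$, this will follow from
$$
D^{4/3}\nu(\Z^{10})\lesssim\Omega L.
$$
We use Lemma~\ref{l:poisson} with $\ell=1$. If $b\le L^{-3}$ we take
$F=N_m^{1/2}$ again, and obtain
$$
D^{4/3}\nu(\Z^{10})\lesssim mD^{4/3}=\Omega bL^4\le\Omega L.
$$
If $b>L^{-3}$ then $D=\Xi^3L^3>b$, by \eqref{eq:rel}. We take
$F=1_{b\mid C(\x)}N_m^{1/2}$ and $m'=bm$. Then $\EE F\lesssim m/b$ and
$\EE F^2\lesssim m^2/b$, whence
$$
D^{4/3}\nu(\Z^{10})\lesssim mD^{4/3}b^{-1}+mD^{5/6}
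\le\Omega L^4+\Omega L^{5/2}.
$$
This establishes \eqref{eq:second}.
\end{proof}

\section{The truncated singular series}\label{s:major}

It remains to prove Proposition~\ref{p:major}. By \eqref{eq:box} we may
replace $z_1$ by $y=C(\z)$ as a variable of integration on $\B$. Thus
$I_q(\0)=\int\phi(y)h(q/Q,y)\dd y$, where $\phi$ is smooth and supported on
$[-\frac12,\frac12]$, with $\phi,\phi'\lesssim1$. The number
$\mathfrak I=\phi(0)$ is the integral of $w/|\partial_1C|$ over the
hypersurface $C=0$, with respect to $z_2,\ldots,z_{10}$. If these coordinates
are within a suitable distance $(2M)^{-O(1)}$ of those of $\z_0$, then
\eqref{eq:box} provides a zero above them at which $w=1$. Hence
$\mathfrak I\gtrsim1$. Moreover \eqref{eq:h} shows that
$I_q(\0)-\mathfrak I\lesssim q/Q$. By Lemma~\ref{l:zero} and \eqref{eq:conv} we
deduce that
$$
\sum_{q\le Q}A(q)I_q(\0)-\mathfrak I\sum_{q\le Q}A(q)\lesssim Q^{-1/4}.
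$$

Let $Q_0$ be the least common multiple of the positive integers up to $Q$, and
put $\mathfrak S=\sum_{q\mid Q_0}A(q)$. We compare this with the truncated sum
by grouping prime powers, as in \cite[\S7]{BDE}. Each $q\mid Q_0$ is a product
of at most $1+\log q/\log Q$ pairwise coprime factors, none exceeding
$Q^2=P^3$. Applying Lemma~\ref{l:zero} to each of them gives
$A(q)\lesssim q^{O(\ve)}A^*(q)$. It follows from \eqref{eq:conv} that
$$
\mathfrak S-\sum_{q\le Q}A(q)\lesssim Q^{-1/4}.
$$
The next result therefore completes the proof.

\begin{lemma}
We have $\mathfrak S\gtrsim1$.
\end{lemma}

\begin{proof}
We have $\mathfrak S=\prod_{p^i\|Q_0}\sigma_p$, where $p^{9i}\sigma_p$ is the
number of zeros of $C$ modulo $p^i$. The linear map $\x\mapsto\HH(\x)$ is
injective over $K$, since $C$ is anisotropic. We enlarge $\Delta$ so that it is
divisible by a non-zero maximal minor of this map, and by all primes below a
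suitable constant. We still have $\Delta\lesssim1$.

Let $p\nmid\Delta$. Since $S_p(\0)\ll p^{17/2}$ and there are $O(p^5)$ singular
zeros modulo $p$, there are $p^9(1+O(p^{-3/2}))$ non-singular ones. By Hensel's
lemma, the product of $\sigma_p$ over these primes is $\gg1$.

Now let $v_p(\Delta)=\kappa\ge1$. We claim that $C$ has a zero in $\Z_p^{10}$
at which $v_p(\nabla C)\le3\kappa$. By Lewis' theorem \cite{lewis} there is a
primitive zero $\x\in\Z_p^{10}$, and we may assume that
$v_p(\nabla C(\x))>3\kappa$. Some entry of $\HH(\x)$ has valuation at most
$\kappa$. Hence there exists $\y\in\Z^{10}$ for which
$\beta=\x\cdot\nabla C(\y)$ has $v_p(\beta)\le\kappa$. Then
$\alpha=\beta^{-2}\,\y\cdot\nabla C(\x)$ lies in $p\Z_p$, and
$$
C(u\x+\beta\y)=\beta^3(\alpha u^2+u+C(\y)).
$$
The quadratic has a root $u\in\Z_p$ at which its derivative is a unit, and the
claim follows.

By Hensel's lemma, nine suitable coordinates of such a zero may be altered by
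arbitrary multiples of $p^{6\kappa+1}$, and the equation solved for the tenth.
Thus $\sigma_p\ge p^{-9(6\kappa+1)}\ge p^{-63\kappa}$. Altogether we have
$\mathfrak S\gg\Delta^{-63}\gtrsim1$.
\end{proof}

\end{document}
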